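\documentclass[oneside,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\db}{\overline{\partial}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{que}[thm]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Dense orbits of the Cremona action]{Dense orbits of the Cremona action on configurations of points in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Weyl group $W_n$ acts birationally on the moduli space of $n$ points of the complex projective plane. We prove that this action has dense orbits for the euclidean topology as soon as $n\geq 10$, and this bound is sharp. As a consequence, in each Picard number at least $11$, a single rational surface approximates all the others: it is an ergodic complex structure in the sense of Verbitsky.
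\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

A rational surface is usually a blow-up of the plane in more than one way. Coble showed that the passage from one set of centers to another is governed by a birational action of a Coxeter group, the \emph{Cremona action}. For rational surfaces, it plays the role of the action of a mapping class group on a Teichm\"uller space. Its periodic orbits have been classified. We show here that, from ten points on, it also has dense orbits.

Section~\ref{sec:overview} states the results and compares them with earlier work. Section~\ref{sec:family} describes the action of the affine subgroup $W_9$ in terms of the cubic through the first nine points. In Section~\ref{sec:drift}, we perturb the automorphisms of Halphen surfaces and compute the slow motion that results. This motion is used in Section~\ref{sec:invariant} to prove the main theorem.

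\section{Overview}\label{sec:overview}

\subsection{The Cremona action}
Fix $n\geq 5$. Let $M_n$ be the set of ordered $n$-tuples $(p_1,\ldots,p_n)$ of distinct points of $\P^2(\C)$, no three of them collinear, modulo $\mathsf{PGL}_3(\C)$. Sending $p_1,\ldots,p_4$ to the standard frame identifies $M_n$ with a Zariski open subset of $(\P^2)^{n-4}$. Unless otherwise stated, we use the euclidean topology.

The symmetric group acts on $M_n$. One also gets a birational involution of $M_n$ by applying to $p_4,\ldots,p_n$ the standard quadratic transformation centered at $p_1,p_2,p_3$. Together, they define a birational action of the Coxeter group $W_n$ with diagram $T_{2,3,n-3}$ (see \cite{coble} and \cite[Chap.~VI]{DO}). This is the \textbf{Cremona action}.

For $w\in W_n$, let $U_w$ be the largest Zariski open subset of $M_n$ on which $w$ is an open embedding into $M_n$. The set $M_n^\circ=\bigcap_w U_w$ is residual, and $W_n$ acts on it by homeomorphisms. Two configurations in the same orbit have isomorphic blow-ups.

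\subsection{Dense orbits}

\begin{thm}\label{thm:main}
Let $n\geq 10$ and let $\Gamma$ be a finite index subgroup of $W_n$. Given non-empty open subsets $O_1$ and $O_2$ of $M_n$, there exists $w\in \Gamma$ such that $w(O_1\cap U_w)$ intersects $O_2$. Consequently, the points of $M_n^\circ$ whose $\Gamma$-orbit is dense form a residual subset of $M_n$.
\end{thm}

The bound is optimal. For $n\leq 8$ the group $W_n$ is finite, and for $n=9$ it preserves the $j$-invariant of the cubic through the nine points.

Several other aspects of this action are well understood. Hirschowitz~\cite{hirschowitz} studied the generic configuration from the algebraic point of view, and proved that its blow-up has no non-trivial automorphism. Cantat and Dolgachev~\cite{CDo} classified the periodic orbits. On configurations contained in a cubic, the action is linear in the group law of that curve, a fact used by McMullen~\cite{mcmullen} to construct automorphisms of positive entropy. The action of $W_9$ on a tenth point is Sakai's elliptic Painlev\'e equation~\cite{sakai}. To our knowledge, the existence of a dense orbit was open for every $n\geq 10$.

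\smallskip
\noindent\textbf{Notes on the proof.--} If the first nine points are the base points of a Halphen pencil, a finite index subgroup of $W_9$ fixes them and translates the other points along the genus $1$ curves of the pencil. Combining such twists along distinct fibrations is a method of Cantat~\cite{cantat}. It was developed by Cantat and Dujardin in~\cite{CDu1} and, for blow-ups of the plane along a cubic, in~\cite{CDu2}. In those papers the twists act on one fixed surface. Here they exist only on a countable union of hypersurfaces of $M_n$, and we need a way to move from one curve of the pencil to another.

At distance $\e$ from such a hypersurface, $1/|\e|$ iterates of a twist produce a drift of order $1$ across the pencil. Slow motions of this kind go back to Boutroux~\cite{boutroux}; see~\cite{joshi, holroyd} for discrete Painlev\'e equations. The main point is that \emph{the drifts associated to $\e$ and $i\e$ do not commute}. We compute their bracket on surfaces with two reducible fibers, and find rotations of the base of the pencil around two distinct centers. Two such rotations are enough for transitivity, by an argument in the spirit of Goldman's use of twist flows~\cite{goldman}. A second Halphen pencil provides the points, close to the hypersurface, from which the drift can be restarted.

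\subsection{Ergodic complex structures}
Following Verbitsky~\cite{verbitsky}, a complex structure on a compact manifold is \textbf{ergodic} if the structures isomorphic to it are dense in its connected component of the space of complex structures. He proved that almost all hyperk\"ahler manifolds and complex tori of dimension at least $2$ have this property. His proof relies on a period map to a homogeneous space. No such description is available for $M_n$, but Theorem~\ref{thm:main} gives the following.

\begin{cor}\label{cor:ergodic}
Let $n\geq 10$ and let $X_*$ be the blow-up of a configuration with dense $W_n$-orbit. The complex structure of every smooth rational surface of Picard number $n+1$ is a $C^\infty$ limit of complex structures isomorphic to $X_*$. In particular, $X_*$ is ergodic.
\end{cor}

So, in Picard number at least $11$, an isomorphism invariant of rational surfaces that varies continuously in families must be constant.

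\begin{proof}
By density of the orbit and Ehresmann's theorem, the statement holds for the blow-up of any point of $M_n$. Any rational surface $X$ of Picard number $n+1$ is an iterated blow-up of a Hirzebruch surface. The latter has arbitrarily small deformations isomorphic to $\mathbb{F}_0$ or $\mathbb{F}_1$, and the centers of the blow-ups can be carried along and then put in general position. Thus $X$ is a limit of blow-ups of points of $M_n$, which proves the first assertion. The second follows because deformations of rational surfaces are rational~\cite{iitaka}.
\end{proof}

\section{Nine points on a cubic}\label{sec:family}

\subsection{A family of surfaces}
For $\tau$ in the upper half plane $\mathbb{H}$, set $\Lambda_\tau=\Z+\tau\Z$ and embed $E=\C/\Lambda_\tau$ in $\P^2$ as a Weierstrass cubic. Given $x\in\C^9$, blow up the point $x_1$ of $E$, then the point $x_2$ of its strict transform, and so on; the $x_i$ need not be distinct. The resulting surfaces $X_\theta$, $\theta=(\tau,x)$, form a smooth proper family
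\[
\cX\to P:=\mathbb{H}\times\C^9 .
\]
We keep the letter $E$ for the strict transform of the cubic.

Let $(e_0,\ldots,e_9)$ be the usual basis of $\Pic(X_\theta)$. The class of $E$ is $\delta=3e_0-\sum_{i\geq 1} e_i=-K_{X_\theta}$. By adjunction, every $(-2)$-curve is disjoint from $E$. Write
\[
Q:=\delta^\perp=Q_0\oplus\Z\delta,
\]
where $Q_0$ is spanned by $e_0-e_1-e_2-e_3$ and the $e_i-e_{i+1}$, $1\leq i\leq 7$. The lattice $Q_0$ is unimodular, of type $E_8$.

Define a linear form $\varphi$ by $\varphi(e_0)=0$ and $\varphi(e_i)=x_i$. For $v\in Q$, the class of $\varphi(v)$ modulo $\Lambda_\tau$ is the restriction of $\mathcal{O}(v)$ to $E$, viewed in $\Pic^0(E)=E$. As coordinates on $P$, we use
\[
\tau,\qquad q=\varphi(\delta),\qquad \chi=\varphi|_{Q_0}\in\Hom(Q_0,\C)\simeq\C^8 .
\]

There is a unique meromorphic $2$-form $\Omega$ on $X_\theta$ with divisor $-E$ and residue $dz$, where $z$ is the flat coordinate on $E$. If $C$ is a $2$-cycle in $X_\theta\setminus E$ of class $v\in Q$, then
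\begin{equation}\label{eq:period}
\frac{1}{2\pi i}\int_C\Omega\ \in\ \pm\varphi(v)+\Lambda_\tau .
\end{equation}
This is the classical period computation (see~\cite{looijenga}). For general $\theta$, each simple root of $Q$ is the difference of two disjoint exceptional curves. It is represented by these curves, punctured along $E$ and joined by a tube over a path in $E$. The form vanishes on the curves, and its integral on the tube is given by the residue formula. Cycles of class zero are homologous to tubes over loops. The other parameters follow by continuity.

\subsection{The affine Weyl group}
View $W_9$ as a group of isometries of $\Pic(X_\theta)$ fixing $\delta$. An element $w$ transforms $P$ by fixing $\tau$ and replacing $\varphi|_Q$ with $\varphi\circ w|_Q$. The next lemma is well known.

\begin{lem}\label{lem:lift}
This transformation lifts to a bimeromorphic transformation of $\cX$ with the following properties.
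\begin{enumerate}
\item For general $\theta$, it restricts on $X_\theta$ to the isomorphism given by the Cremona action, which pulls $e_i$ back to $w(e_i)$.
\item For every $\theta$, it is a local biholomorphism at all points of $X_\theta$ outside finitely many $(-2)$-curves.
\end{enumerate}
\end{lem}

\begin{proof}
Consider first the transposition $(i,i+1)$. The family obtained after $i+1$ blow-ups maps onto the family in which the last two are replaced by the blow-up of the length two subscheme $x_i+x_{i+1}$ of $E$. This second family is symmetric in $x_i$ and $x_{i+1}$. The map contracts only the $(-2)$-curves of class $e_i-e_{i+1}$, which appear when the two points coincide.

For the quadratic transformation, stop after three blow-ups. We get a family of weak del Pezzo surfaces. The system $|2e_0-e_1-e_2-e_3|$ defines a bimeromorphic map to the transformed family, which is an isomorphism on the general fiber. It is birational on every fiber: when the three points are collinear, the moving part of the system is $|e_0|$. So it is an isomorphism in codimension $1$, and it identifies the relative anticanonical models. These are obtained by contracting the $(-2)$-curves of the fibers.

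In both cases the remaining centers lie on $E$, away from the contracted curves. This proves the lemma for the generators. On each fiber, the isomorphism between the contracted surfaces lifts to their minimal resolutions. So points outside all $(-2)$-curves are mapped to points of the same kind, and the lemma follows by composition.
\end{proof}

Adding an element of $\Hom(Q,\Lambda_\tau)$ to $\varphi|_Q$ changes the $x_i$ by periods and by a common translation of order $1$ or $3$. Such a translation of $E$ is induced by a projective transformation. We obtain automorphisms of $\cX$ that preserve the basis $(e_i)$, and we call them \textbf{deck transformations}.

For $\alpha\in Q_0$, the group $W_9$ contains the translation
\[
T_\alpha(v)=v+(v\cdot\delta)\alpha-\Big(v\cdot\alpha+\tfrac12(\alpha\cdot\alpha)(v\cdot\delta)\Big)\delta
\]
(see \cite[\S 2.4]{CDo}). It fixes $\tau$ and $q$, and it replaces $\chi(v)$ with $\chi(v)-(v\cdot\alpha)q$.

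\subsection{The other points, and invariant sets}\label{par:invariant}
From now on $n\geq 10$, $k=n-9$ and $M=M_n$. Let $\cY\to P$ be the $k$-fold fiber product of $\cX$. Its points are written $(\theta;p_{10},\ldots,p_n)$, with $p_j\in X_\theta$. The lifts defined above act diagonally on $\cY$.

Let $\cY^*\subset\cY$ be the dense open set where $q\notin\Lambda_\tau$ and the $n$ points define an element of $M$. There, $E$ is the only cubic through the first nine points. So the natural map $\kappa\colon\cY^*\to M$ is a local biholomorphism onto a Zariski open set $M^*$.

To prove Theorem~\ref{thm:main}, we may assume that $\Gamma$ is normal in $W_n$. Let $d$ be its index. We say that $Z\subset M$ is \textbf{invariant} if it is the closure of an open set and $w(Z\cap U_w)\subset Z$ for all $w\in\Gamma$. Since $\Gamma$ is normal, the image of an invariant set under a permutation is invariant. We shall prove that \emph{a non-empty invariant set is equal to $M$}.

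Given an invariant set $Z$, let $\widetilde Z$ be the closure of $\kappa^{-1}(Z)$ in $\cY$. It is the closure of its interior, and $\widetilde Z\cap\cY^*=\kappa^{-1}(Z)$. It is preserved by deck transformations, and by $T_\alpha^{d}$ at every point where this map is a local biholomorphism.

\section{Halphen twists and their drift}\label{sec:drift}

\subsection{Setting}
Fix $m\geq 2$ and a pair $(r,r')$ of order exactly $m$ in $(\Q/\Z)^2$, with chosen representatives in $\Q$. Set
\[
\e=q-r-r'\tau ,
\]
so that $(\tau,\chi,\e)$ are coordinates on $P$. When $\e=0$, the normal bundle of $E$ has order $m$. Then $X_\theta$ is a \textbf{Halphen surface}: $|mE|$ is a pencil without base points, which defines a relatively minimal genus $1$ fibration \cite[\S 2.1]{CDo}.

Let $\lambda\colon X_\theta\setminus E\to\C$ be this fibration; it has a pole of order $m$ along $E$. Since the parameter space $\{\e=0\}$ is Stein and contractible, we can choose $\lambda$ holomorphically in $(\tau,\chi)$. Let $B$ be the set of triples $b=(\tau,\chi,\lambda)$ for which the fiber $F_b$ is smooth. It is a connected open subset of $\mathbb{H}\times\C^8\times\C$. Let $\cX_0\subset\cX$ be the union of these fibers.

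Write $\Omega=d\lambda\wedge d\xi$ along $F_b$. This defines a flat coordinate $\xi$ on $F_b$, and we denote by $\rho(b)$ the area of $F_b$ in this coordinate. The function $\rho$ is positive and real analytic. On each surface, \emph{$\rho$ is locally integrable on $\C$}, including near the singular fibers. Indeed, its integral over a disk is proportional to that of $\Omega\wedge\overline\Omega$ over a relatively compact subset of $X_\theta\setminus E$.

For $\alpha\in Q_0$, compose $T_{m\alpha}$ with a deck transformation to get a map $g_\alpha$ that fixes $\tau$ and $\e$ and acts on $\chi$ by
\begin{equation}\label{eq:g}
\chi(v)\longmapsto\chi(v)-m(v\cdot\alpha)\,\e .
\end{equation}
Smooth fibers do not meet $(-2)$-curves, so $g_\alpha$ is a local biholomorphism along $\cX_0$.

\begin{lem}[see {\cite[\S 2.4]{CDo}}]\label{lem:twist}
Up to a global sign, $g_\alpha$ acts on $F_b$ as the translation by $t_\alpha(b):=\mathcal{O}(\alpha)|_{F_b}\in\Pic^0(F_b)$.
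\end{lem}

\begin{proof}
By continuity, we may take $(\tau,\chi)$ very general, so that all fibers are irreducible. The translation by $t_\alpha$ extends to an automorphism of $X_\theta$. Restricting to the generic fiber, we see that it sends a class $v$ to $v+m(v\cdot\delta)\alpha$ modulo $\Z\delta$. The only isometry with this property is $T_{m\alpha}$. Finally, an automorphism of $X_\theta$ is determined by its action on the Picard group.
\end{proof}

Locally on $B$, we use the coordinate $\xi$ to view $t_\alpha$ as a holomorphic function, defined up to periods.

\subsection{The drift}
The function $\lambda$ is defined only on $\{\e=0\}$. We extend it in such a way that its increment under $g_\alpha$ does not depend, to first order, on the position along the fibers.

\begin{pro}\label{pro:drift}
There are a smooth extension $\tilde\lambda$ of $\lambda$ to a neighborhood of $\cX_0$ in $\cX$ and smooth functions $y_\alpha\colon B\to\C$ such that
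\begin{equation}\label{eq:drift}
\tilde\lambda\circ g_\alpha=\tilde\lambda+\e\, y_\alpha(\tau,\chi,\tilde\lambda)+O(|\e|^2),
\end{equation}
locally uniformly along $\cX_0$. Moreover, if $t_\alpha(b)=0$, then at the point $b$ we have
\begin{equation}\label{eq:dbar}
\db y_\alpha=\pm\frac{\pi m}{\rho}\;\overline{dt_\alpha}.
\end{equation}
\end{pro}

\begin{proof}
\noindent\textbf{Step 1.--} Choose local holomorphic extensions $\lambda_j$ of $\lambda$, and glue them by a partition of unity. The result satisfies $\tilde\lambda=\lambda_j+\e u_j$ with $u_j$ smooth. Hence $\db\tilde\lambda=\e\eta$, where $\eta=\db u_j$ is a smooth $(0,1)$-form near $\cX_0$.

By Hodge theory with parameters, $\eta|_{F_b}=c(b)\,d\bar\xi+\db u$ for smooth functions $c$ on $B$ and $u$ on $\cX_0$. Extend $u$ and replace $\tilde\lambda$ with $\tilde\lambda-\e u$. We now have
\[
\eta|_{F_b}=c(b)\,d\bar\xi .
\]

\noindent\textbf{Step 2.--} The map $g_\alpha$ preserves $\e$, and it preserves $\lambda$ on $\cX_0$. So $\tilde\lambda\circ g_\alpha-\tilde\lambda=\e y$ for a smooth function $y$, and
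\[
\db y=g_\alpha^*\eta-\eta .
\]
Since $g_\alpha$ is a translation on $F_b$, the right hand side vanishes in restriction to $F_b$. Thus $y$ is holomorphic on $F_b$, hence equal to a constant $y_\alpha(b)$. This proves~\eqref{eq:drift}.

If $t_\alpha(b)=0$, then $g_\alpha$ fixes $F_b$ pointwise. Its differential adds to a vector tangent to $\cX_0$ the vertical vector $\pm dt_\alpha(v)\,\partial_\xi$, where $v$ is the projection of that vector to $T_bB$. Therefore $\db y_\alpha=\pm c\,\overline{dt_\alpha}$ at $b$.

\noindent\textbf{Step 3.--} It remains to compute $c(b)$. Keep $(\tau,\chi)$ fixed and let $\e$ vary. The level set of $\tilde\lambda$ that continues $F_b$ is a smooth torus $F_\e$ of class $m\delta$. Locally, $\Omega=(1+O(\e))\,d\lambda_j\wedge d\xi$, and $d\lambda_j=-\e\,du_j$ on $F_\e$. Hence
\[
\int_{F_\e}\Omega=-\e\int_{F_b}\eta\wedge d\xi+O(|\e|^2)=-2i\,c\,\rho\,\e+O(|\e|^2).
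\]
By~\eqref{eq:period} and continuity, this integral equals $\pm2\pi i\,m\e$. So $c=\pm\pi m/\rho$.
\end{proof}

Let $\cY_0\subset\cY$ be the set where $\e=0$ and all the points $p_{10},\ldots,p_n$ are in $\cX_0$. We have a proper submersion
\[
\varpi=(\tau,\chi,\lambda_{10},\ldots,\lambda_n)\colon\cY_0\to\cB,\qquad \lambda_j=\lambda(p_j),
\]
onto the $k$-fold fiber product $\cB$ of $B$. Its fibers $A_b$ are products of $k$ curves of genus~$1$. Define a vector field $Y_\alpha$ on $\cB$ by the equations
\[
\dot\tau=0,\qquad \dot\chi(v)=-m(v\cdot\alpha),\qquad \dot\lambda_j=y_\alpha(\tau,\chi,\lambda_j).
\]
For $u\in\C$, multiplying the right hand sides by $u$ gives a vector field $uY_\alpha$. We denote its time one map by $\Phi_{\alpha,u}$, on the open set where it is defined.

\begin{cor}\label{cor:euler}
Suppose that $\Phi_{\alpha,u}$ is defined at $b\in\cB$. Let $y_N\in\cY$ converge to a point of $A_b$, with $\e(y_N)=u/N$. Then $g_\alpha^N(y_N)$ is well defined for large $N$ and stays in a compact set. All its cluster values lie in the fiber over $\Phi_{\alpha,u}(b)$.
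\end{cor}

\begin{proof}
Extend $\varpi$ to a map $\tilde\varpi$ by using $\tilde\lambda$. Choose a compact neighborhood $C\subset\cB$ of the trajectory of $b$. For small $\e_0$, the points near $\cY_0$ with $\tilde\varpi\in C$ and $|\e|\leq\e_0$ form a compact set. On it, \eqref{eq:g} and~\eqref{eq:drift} give
\[
\tilde\varpi\circ g_\alpha=\tilde\varpi+\e\, Y_\alpha\circ\tilde\varpi+O(|\e|^2).
\]
Since $g_\alpha$ preserves $\e$, the points $\tilde\varpi(g_\alpha^l y_N)$, $0\leq l\leq N$, form an Euler scheme for $uY_\alpha$. Its step is $1/N$ and its error per step is $O(N^{-2})$. By Gronwall's lemma these points stay in $C$ and converge uniformly to the trajectory.
\end{proof}

\subsection{Surfaces with two reducible fibers}
Set $\beta_1=e_1-e_2$ and $\beta_2=e_3-e_4$. A parameter $\theta$ with $\e=0$ is \textbf{special} if $\varphi(\beta_1)=\varphi(\beta_2)=0$ and
\begin{equation}\label{eq:special}
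\{v\in Q\;;\;\varphi(v)\in\Lambda_\tau\}\subset\Q\beta_1+\Q\beta_2+\Q\delta .
\end{equation}
Special parameters are dense in $\{\e=\varphi(\beta_1)=\varphi(\beta_2)=0\}$, because~\eqref{eq:special} excludes only countably many hypersurfaces of this space.

Fix a special parameter. Since $x_1=x_2$ and $x_3=x_4$, each $\beta_i$ is the class of a $(-2)$-curve $R_i$, contained in a fiber $\{\lambda=c_i\}$. Let $\Sigma\subset\C\setminus\{c_1,c_2\}$ be the set of values of $\lambda$ whose fiber is smooth. Its complement is finite.

\begin{lem}\label{lem:distinct}
The values $c_1$ and $c_2$ are distinct.
\end{lem}

\begin{proof}
A component of a reducible fiber is a $(-2)$-curve, so it is disjoint from $E$. By~\eqref{eq:special}, its class is $v=a_1\beta_1+a_2\beta_2+a_3\delta$ with $a_i\in\Q$. We have $2a_i=-v\cdot\beta_i\in\Z$ for $i=1,2$, and $a_1^2+a_2^2=1$. Thus $(a_1,a_2)$ is $(\pm1,0)$ or $(0,\pm1)$. Components of the first kind are disjoint from those of the second. Since fibers are connected, none contains both $R_1$ and $R_2$.
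\end{proof}

\begin{lem}\label{lem:derivative}
Set $\mu=\varphi(\beta_i)$. The section $t_{\beta_i}$ vanishes on $\{\mu=0\}$. Above a special parameter,
\[
dt_{\beta_i}=\pm\frac{d\mu}{\lambda-c_i}.
\]
\end{lem}

\begin{proof}
Take $i=1$; the other case is identical. When $\mu=x_1-x_2$ vanishes, $\beta_1$ is the class of a curve disjoint from the smooth fibers. This gives the first assertion, and $dt_{\beta_1}$ is a multiple of $d\mu$.

Choose coordinates $(z,w)$ on $\P^2$ near $x_2$ such that $E=\{w=0\}$ and $z$ extends the flat coordinate of $E$. The formula $w=(z-x_1)(z-x_2)s$ defines a chart $(z,s)$ on $X_\theta$, in which $E=\{s=0\}$ and
\[
\Omega=h\,\frac{ds}{s}\wedge dz,\qquad h=1\ \text{ on }\ \{w=0\}.
\]
For $\mu\neq0$, the exceptional curves $e_1$ and $e_2$ are $\{z=x_1\}$ and $\{z=x_2\}$. For $\mu=0$, the curve $\{z=x_2\}$ is $e_2$, and it meets $R_1$ at $s=\infty$. On this curve $\lambda$ is a polynomial of degree $m$ in $1/s$, with constant term $c_1$. So, if $s_1(\lambda),\ldots,s_m(\lambda)$ are its intersection points with a general fiber, the product of the $1/s_l$ is a constant multiple of $\lambda-c_1$.

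Along the fiber, $d\xi=h\,dz/(s\,\partial_s\lambda)$. For small $\mu$, the fiber meets each of $e_1$ and $e_2$ in $m$ points close to the $s_l$. By the Abel--Jacobi theorem, $t_{\beta_1}$ is the sum of the integrals of $d\xi$ along the $m$ short arcs joining these points in pairs. Thus
\[
t_{\beta_1}=\pm\mu\sum_{l=1}^m\frac{s_l'(\lambda)}{s_l(\lambda)}+O(\mu^2)=\mp\frac{\mu}{\lambda-c_1}+O(\mu^2).
\]
The formula extends to all $\lambda\in\Sigma$ by continuity.
\end{proof}

Let $V_i$ be the vector field on $\Sigma$ defined by
\begin{equation}\label{eq:V}
\dot\lambda=\sqrt{-1}\;\frac{\lambda-c_i}{\rho(\lambda)\,|\lambda-c_i|^2}.
\end{equation}
Its trajectories lie on the circles centered at $c_i$.

\begin{pro}\label{pro:bracket}
The Lie bracket of the real vector fields $Y_{\beta_i}$ and $\sqrt{-1}\,Y_{\beta_i}$ preserves $\tau$ and $\chi$. On the slice $\Sigma^k\subset\cB$ above a special parameter, it equals $\pm4\pi m^2\,(V_i,\ldots,V_i)$.
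\end{pro}

\begin{proof}
Write $y=y_{\beta_i}$, and let $Y$ be the $(1,0)$-part of $Y_{\beta_i}$. As derivations, the two fields are $Y+\overline Y$ and $\sqrt{-1}\,(Y-\overline Y)$. Their $\tau$ and $\chi$ components are constant, so those of the bracket vanish. Its $\lambda_j$ component is $2\sqrt{-1}\;\overline Yy$, evaluated at $(\tau,\chi,\lambda_j)$. Now $d\mu(Y)=-m(\beta_i\cdot\beta_i)=2m$. By~\eqref{eq:dbar} and Lemma~\ref{lem:derivative},
\[
\overline Yy=\pm\frac{\pi m}{\rho}\cdot\frac{2m}{\overline{\lambda_j-c_i}},
\]
and the result follows.
\end{proof}

\subsection{Minimal translations}
The next lemma is a form of the twisting property of \cite{cantat, CDu1}. The previous computation gives a short proof.

\begin{lem}\label{lem:minimal}
For $b$ in a dense subset of $\cB$, every orbit of $g_{\beta_1}^d$ in $A_b$ is dense in $A_b$.
\end{lem}

\begin{proof}
Locally on $B$, write $t_{\beta_1}=a_1\omega_1+a_2\omega_2$, where $(\omega_1,\omega_2)$ is a basis of periods of $d\xi$ and the $a_l$ are real. Differentiating with $(\tau,\chi)$ fixed, we obtain
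\[
\omega_1\,da_1+\omega_2\,da_2=f\,d\lambda,\qquad f=\partial_\lambda t_{\beta_1}-a_1\partial_\lambda\omega_1-a_2\partial_\lambda\omega_2 .
\]
The function $f$ is real analytic and does not depend on the local choices. Where $f\neq0$, the map $\lambda\mapsto(a_1,a_2)$ is a local diffeomorphism.

Suppose that $f\equiv0$, so that the $a_l$ are locally independent of $\lambda$. Near a special parameter, choose the determination of $t_{\beta_1}$ that vanishes for $\mu=0$. Differentiate in the real and imaginary directions of $\mu$. By Lemma~\ref{lem:derivative}, both $(\lambda-c_1)^{-1}$ and $\sqrt{-1}\,(\lambda-c_1)^{-1}$ are combinations of $\omega_1$ and $\omega_2$ with locally constant real coefficients. Comparing areas, we see that $\rho\,|\lambda-c_1|^2$ is constant on $\Sigma$. This contradicts the integrability of $\rho$ near $c_1$.

Since $B$ is connected, $f\neq0$ on a dense open set. So, for a dense set of $b\in\cB$, the $2k$ numbers $a_l(\tau,\chi,\lambda_j)$ and the number $1$ are linearly independent over $\Q$. Kronecker's theorem concludes the proof.
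\end{proof}

\section{Invariant sets}\label{sec:invariant}

\subsection{Two rotations}
We keep a special parameter fixed. Only three facts are used in this paragraph: $c_1\neq c_2$, the set $\C\setminus\Sigma$ is finite, and $\rho$ is positive, real analytic and integrable near $c_1$.

\begin{lem}\label{lem:rotations}
Let $O$ be a non-empty open subset of $\Sigma^k$ which is invariant under the local flows of $(V_1,\ldots,V_1)$ and $(V_2,\ldots,V_2)$. Then $O$ is dense.
\end{lem}

\begin{proof}
Let $C$ be the closure of $O$ in $\Sigma^k$, and number the coordinates $\lambda_1,\ldots,\lambda_k$. Call a vector field on an open subset of $\Sigma$ \emph{free} if one stays in $C$ when $\lambda_1$ moves along its trajectories and the other coordinates are fixed.

\smallskip
\noindent\textbf{Step 1.--} \emph{$V_1$ is free on a small punctured disk $D$ centered at $c_1$.}

Its period on the circle of radius $R$ is
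\[
\Theta(R)=R^2\int_0^{2\pi}\rho(c_1+Re^{i\vartheta})\,d\vartheta .
\]
The integrability of $\rho$ means that $\Theta(R)/R$ is integrable near $0$. So the positive real analytic function $\Theta$ is not constant near $0$. Consequently, a dense set of points of $O$ with $\lambda_1\in D$ has two properties:
\begin{itemize}
\item the circles centered at $c_1$ through $\lambda_2,\ldots,\lambda_k$ are contained in $\Sigma$;
\item the frequency of $V_1$ at $\lambda_1$ is not a rational combination of its frequencies at $\lambda_2,\ldots,\lambda_k$.
\end{itemize}
For such a point, the closure of the diagonal trajectory contains the circle obtained by rotating $\lambda_1$ alone. We conclude by taking limits.

\smallskip
\noindent\textbf{Step 2.--} \emph{If $V$ is free and $h$ is a time $s$ map of $V_1$ or $V_2$, then $h_*V$ is free.}

The map $h^{-1}$ is defined outside finitely many circles. So, for a dense set of points of $C$, we can apply $h^{-1}$ to all coordinates, move the first one along $V$, and apply $h$ to all coordinates. Again we conclude by taking limits.

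\smallskip
\noindent\textbf{Step 3.--} \emph{Conclusion.}

The fields $V_1$ and $V_2$ are independent outside the line through $c_1$ and $c_2$, and they are transverse to that line. So the orbits generated by their local flows are open. As $\Sigma$ is connected, there is only one orbit.

Suppose that all images of $V_1$ under small time maps of $V_2$ are collinear to $V_1$ on $D$. Then so is $[V_1,V_2]$. With $R=|\lambda-c_1|$, this gives $V_1(V_2R)=0$, so $V_2R$ is constant on the small circles centered at $c_1$. This is absurd, because $V_2R$ vanishes exactly on the line through $c_1$ and $c_2$.

Hence there are two free vector fields that are independent at some point. By Step~2 the same is true at every point of $\Sigma$. It follows that each slice of $C$ in the direction of $\lambda_1$ is open and closed in $\Sigma$. This applies to every coordinate, so $C=\Sigma^k$.
\end{proof}

\subsection{A second pencil}
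Let $Z\subset M$ be an invariant set. Since $\varpi$ is proper, $\varpi(\widetilde Z\cap\cY_0)$ is closed in $\cB$. Denote its interior by $\cU$.

\begin{lem}\label{lem:saturation}
The set $\varpi^{-1}(\cU)$ is contained in $\widetilde Z$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:minimal}, $A_b\subset\widetilde Z$ for a dense set of $b\in\cU$. The map $\varpi$ is open and $\widetilde Z$ is closed.
\end{proof}

To apply Corollary~\ref{cor:euler}, we need points of $\widetilde Z$ that approach $\cY_0$ from every direction. This is where an element outside $W_9$ is used.

\begin{lem}\label{lem:disk}
For $b$ in a dense subset of $\cU$, there is a holomorphic disk in $\widetilde Z$, centered at a point of $A_b$, on which $\e$ is a local coordinate.
\end{lem}

\begin{proof}
Let $H\subset M^*$ be the set of configurations for which $q$ has order exactly $m$ in $E$. It is a smooth algebraic hypersurface. Every point of order $m$ can be written $r+r'\tau$ in a suitable basis of periods, so $H=\kappa(\cY^*\cap\{\e=0\})$. In particular, $H$ is connected, hence irreducible.

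The Zariski open subset $H_0=\kappa(\cY^*\cap\cY_0)$ of $H$ is partitioned into the sets $\kappa(\cY^*\cap A_b)$, which we call \emph{leaves}. This equivalence relation is algebraic: the first nine points are fixed, and each of the others stays on one curve of the pencil. Let $\sigma$ be the transposition of $p_1$ and $p_{10}$. Set $H'=\sigma(H)$ and $H_0'=\sigma(H_0)$; the latter also comes with leaves.

\smallskip
\noindent\textbf{Step 1.--} \emph{There is an irreducible component $J$ of $H\cap H'$, and a non-empty Zariski open subset $J_0\subset J\cap H_0\cap H_0'$, along which $H$ and $H'$ are transverse and $J$ is transverse to the leaves in both $H_0$ and $H_0'$.}

Choose points $x_1,\ldots,x_n$ on a smooth cubic such that $x_1+\cdots+x_9$ and $x_2+\cdots+x_{10}$ are distinct points of order $m$, and which are otherwise general. They define a point $y_0\in H\cap H'$. Near $y_0$, coordinates on $H$ are given by
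\[
(\tau,\chi,z,w,p_{11},\ldots,p_n),
\]
where $(z,w)$ are coordinates of $p_{10}$ with $E=\{w=0\}$.

On $\{w=0\}$, the cubic through $p_2,\ldots,p_{10}$ is $E$ itself. So the natural local equation of $H'$ restricts there to $\pm z$ plus a function of $(\tau,\chi)$. Thus $H$ and $H'$ are transverse at $y_0$, and the component $J$ of $H\cap H'$ through $y_0$ has local coordinates $(\tau,\chi,w,p_{11},\ldots,p_n)$.

Now $\lambda_{10}$ is the product of $w^{-m}$ and a unit, and the fibers close to $E$ are smooth. Hence $J$ contains points of $H_0$ at which $\varpi|_J$ is a submersion. By symmetry, the same holds for $H'$. All these conditions are Zariski open on the irreducible variety $J$, which proves the claim.

\smallskip
\noindent\textbf{Step 2.--} \emph{Conclusion.}

The union of the leaves of $H_0$ that meet $J_0$ is constructible and has non-empty interior in $H$. So it contains a dense Zariski open subset of $H$. Therefore, for a dense set of $b\in\cU$, the fiber $A_b$ contains a point $y\in\cY^*$ with $\kappa(y)\in J_0$.

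By Lemma~\ref{lem:saturation}, $Z$ contains a neighborhood of $\kappa(y)$ in $H$, hence also in $J$. This neighborhood projects onto an open set of leaves of $H_0'$. Applying Lemma~\ref{lem:saturation} to the invariant set $\sigma(Z)$, we deduce that $Z$ contains a neighborhood of $\kappa(y)$ in $H'$. Since $H'$ is transverse to $H$, this neighborhood contains the required disk.
\end{proof}

\subsection{Invariance under the drift}

\begin{pro}\label{pro:fiber}
Let $\theta$ be a special parameter. If the interior of $\widetilde Z$ intersects the fiber $X_\theta^k$ of $\cY\to P$, then $X_\theta^k\subset\widetilde Z$.
\end{pro}

\begin{proof}
We first show that $\cU$ is invariant under every map $\Phi=\Phi_{\alpha,u}$. Take $b\in\cU$ in the domain of $\Phi$ and satisfying Lemma~\ref{lem:disk}. For large multiples $N$ of $d$, the disk contains a point $y_N$ with $\e(y_N)=u/N$, and $y_N$ converges to its center. The points $g_\alpha^N(y_N)$ belong to $\widetilde Z$. By Corollary~\ref{cor:euler}, $\Phi(b)$ belongs to $\varpi(\widetilde Z\cap\cY_0)$. This set is closed, so the same holds for every $b\in\cU$ in the domain of $\Phi$. Since $\Phi$ is open, $\Phi(b)\in\cU$.

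The closure of $\cU$ is therefore invariant under the local flows of $Y_{\beta_i}$ and $\sqrt{-1}\,Y_{\beta_i}$. The flow of their bracket is a limit of products of commutators of these flows, so it also preserves the closure of $\cU$. It then preserves its interior, which is $\cU$.

By assumption, $\cU$ intersects the slice $\Sigma^k$ above $\theta$. By Proposition~\ref{pro:bracket} and Lemma~\ref{lem:rotations}, it is dense in this slice. We conclude with Lemma~\ref{lem:saturation}.
\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{thm:main}}
Let $Z$ be a non-empty invariant set. Denote by $O\subset P$ the projection of the interior of $\widetilde Z$, and set
\[
P_Z=\{\theta\in P\;;\;X_\theta^k\subset\widetilde Z\}.
\]
The first set is open and the second is closed. By Lemma~\ref{lem:lift}, both are invariant under the $T_\alpha^d$ and the deck transformations. Proposition~\ref{pro:fiber} says that every special parameter in $O$, for any choice of $m$ and $(r,r')$, belongs to $P_Z$.

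\smallskip
\noindent\textbf{Step 1.--} \emph{$O$ is contained in $P_Z$.}

It suffices to treat the points $\theta\in O$ for which $q$ generates a dense subgroup of $E$, since they are dense in $O$. Let $L\simeq\Hom(Q_0,\C)$ be the set of parameters with the same $\tau$ and $q$ as $\theta$. Since $Q_0$ is unimodular, the $T_\alpha^d$ and the deck transformations that fix $q$ act on $L$ as the group of translations
\[
\Hom(Q_0,\ \Z\, dq+\Lambda_\tau).
\]
This group is dense. So $L\subset O$, and in particular $O$ contains a point $\theta_*\in L$ with $\varphi(\beta_1)=\varphi(\beta_2)=0$.

As $m$ and $(r,r')$ vary, the special parameters accumulate at $\theta_*$. Those which are close to $\theta_*$ belong to $O$, hence to $P_Z$. Thus $\theta_*\in P_Z$, and then $L\subset P_Z$ by invariance.

\smallskip
\noindent\textbf{Step 2.--} \emph{$Z$ is equal to $M$.}

Since $\widetilde Z$ is the closure of its interior, Step~1 shows that it is the preimage of $P_Z$ in $\cY$. Let $\widehat Z\subset(\P^2)^n$ be the closure of the preimage of $Z$. For a dense set of points of $\widehat Z$, we can therefore replace $p_n$ by any point of $\P^2$ without leaving $\widehat Z$. As $\widehat Z$ is closed, this holds at all its points. The argument also applies to the images of $Z$ under permutations, so any one coordinate can be changed at will. Hence $\widehat Z=(\P^2)^n$ and $Z=M$.

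\smallskip
Now let $O_1\subset M$ be a non-empty open set. The closure of $\bigcup_{w\in\Gamma}w(O_1\cap U_w)$ is invariant, so it is equal to $M$. This is the first assertion of the theorem. For the second, let $O_1$ run through a countable basis of open sets and apply Baire's theorem. \qed

\medskip

The argument takes place near the Halphen hypersurfaces, whose union is dense but has measure zero. It does not show that almost every orbit is dense, and it does not provide an explicit configuration with dense orbit. This leaves two natural questions.

\begin{que}
For $n\geq10$, is the action of $W_n$ on $M_n$ ergodic with respect to the Lebesgue measure class? Does the Cremona action on configurations in a higher dimensional projective space have dense orbits whenever its Coxeter group is neither finite nor affine?
\end{que}

\begin{thebibliography}{99}

\bibitem{boutroux} P.~Boutroux, \emph{Recherches sur les transcendantes de M.~Painlev\'e et l'\'etude asymptotique des \'equations diff\'erentielles du second ordre}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{30} (1913).

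\bibitem{cantat} S.~Cantat, \emph{Sur la dynamique du groupe d'automorphismes des surfaces K3}, Transform. Groups \textbf{6} (2001).

\bibitem{CDo} S.~Cantat and I.~Dolgachev, \emph{Rational surfaces with a large group of automorphisms}, J. Amer. Math. Soc. \textbf{25} (2012), 863--905.

\bibitem{CDu1} S.~Cantat and R.~Dujardin, \emph{Invariant measures for large automorphism groups of projective surfaces}, Transform. Groups.

\bibitem{CDu2} S.~Cantat and R.~Dujardin, \emph{Dynamics of automorphism groups of projective surfaces: classification, examples and outlook}, arXiv:2310.01303.

\bibitem{coble} A.~B.~Coble, \emph{Algebraic geometry and theta functions}, Amer. Math. Soc. Colloq. Publ. \textbf{10}, 1929.

\bibitem{DO} I.~Dolgachev and D.~Ortland, \emph{Point sets in projective spaces and theta functions}, Ast\'erisque \textbf{165} (1988).

\bibitem{goldman} W.~M.~Goldman, \emph{Ergodic theory on moduli spaces}, Ann. of Math. \textbf{146} (1997).

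\bibitem{hirschowitz} A.~Hirschowitz, \emph{Sym\'etries des surfaces rationnelles g\'en\'eriques}, Math. Ann. \textbf{281} (1988).

\bibitem{holroyd} J.~Holroyd, \emph{Elliptic asymptotic behaviour of $q$-Painlev\'e transcendents}, arXiv:2506.05724.

\bibitem{iitaka} S.~Iitaka, \emph{Deformations of compact complex surfaces II}, J. Math. Soc. Japan \textbf{22} (1970).

\bibitem{joshi} N.~Joshi, \emph{A local asymptotic analysis of the first discrete Painlev\'e equation as the discrete independent variable approaches infinity}, arXiv:solv-int/9607006.

\bibitem{looijenga} E.~Looijenga, \emph{Rational surfaces with an anti-canonical cycle}, Ann. of Math. \textbf{114} (1981).

\bibitem{mcmullen} C.~T.~McMullen, \emph{Dynamics on blowups of the projective plane}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{105} (2007).

\bibitem{sakai} H.~Sakai, \emph{Rational surfaces associated with affine root systems and geometry of the Painlev\'e equations}, Comm. Math. Phys. \textbf{220} (2001).

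\bibitem{verbitsky} M.~Verbitsky, \emph{Ergodic complex structures on hyperk\"ahler manifolds}, Acta Math. \textbf{215} (2015); erratum, arXiv:1708.05802.

\end{thebibliography}

\end{document}
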